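\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\bK}{\mathbf K}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bH}{\mathbf H}
\newcommand{\bT}{\mathbf T}
\newcommand{\Sch}{\mathrm{Sch}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\Dctf}{D_{\mathrm{ctf}}}
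\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Deformations of sheaves and Saito's conjecture]{Deformations of constructible sheaves and Saito's conjecture over a general base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the relative form of Saito's conjecture on characteristic classes in characteristic $p>0$. For every morphism of varieties and every universally locally acyclic complex, the relative cohomological characteristic class is the realization of a motivic class. No smoothness, embedding or transversality hypothesis is needed.

The proof determines the motivic homotopy type of the category of constructible sheaves. For a proper scheme $X$, its algebraic $K$-theory becomes the homology of $X$ with coefficients in the $K$-theory of a point. On Grothendieck groups one obtains higher Chow groups with $p$ inverted. We also show, with integer coefficients, that the characteristic class is a complete invariant of classes of sheaves up to deformation.
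\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
Let $k$ be a perfect field of characteristic $p>0$ and $\Lambda$ a finite local ring of residue characteristic $\ell\neq p$. Consider a morphism $f:X\to S$ between separated $k$-schemes of finite type and put $\mathcal K_{X/S}=Rf^!\Lambda$. To a complex $\F\in\Dctf(X,\Lambda)$ which is universally locally acyclic (ULA) over $S$, Verdier's trace attaches a class
\[
C_{X/S}(\F)\in H^0(X,\mathcal K_{X/S});
\]
see \cite{AS07} for $S=\Spec k$ and \cite{LZ22,YZ} in general. For $S=\Spec k$, Saito conjectured that it is the class of the zero-cycle $cc_X(\F)$ obtained by intersecting the characteristic cycle with the zero section \cite[Conjecture 6.8.1]{Sai17}. Yang and Zhao proved this for smooth quasi-projective $X$ \cite{YZ}. Saito, Xiong and Yang then proved it for every closed subscheme of a smooth scheme \cite{SXY}.

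The relative classes drive the proof in \cite{YZ}, and one wants to know that they are algebraic too. Characteristic cycles do not settle this, because they can jump in a ULA family. For example, the extension by zero of the Artin--Schreier sheaf $\LL(tx)$ to $\A^1_x\times\PP^1_t$ is ULA over $\PP^1$. Its fibres are local systems of rank one for $t\ne\infty$, and its fibre at $\infty$ is zero.

Let $H^{\rm BM}_0(X/S)$ be the relative motivic Borel--Moore homology with coefficients in $\mathbb Z[1/p]$, and let $\rho:H^{\rm BM}_0(X/S)\to H^0(X,\mathcal K_{X/S})$ be the \'etale realization. A homotopical construction of Abe \cite{Abe1}, recalled in Definition \ref{def:cc}, gives a class $cc_{X/S}(\F)\in H_0^{\rm BM}(X/S)$ which generalizes $cc_X(\F)$.

\begin{theorem}[Theorem \ref{thm:rel}]\label{intro:rel}
For every $f:X\to S$ as above and every $\F\in\Dctf(X,\Lambda)$ which is ULA over $S$, we have
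\[
C_{X/S}(\F)=\rho(cc_{X/S}(\F))\quad\text{in}\quad H^0(X,\mathcal K_{X/S}).
\]
In particular, if $S$ is smooth of pure dimension $r$, then $C_{X/S}(\F)$ is the cycle class of a canonical element of ${\rm CH}_r(X)[1/p]$.
\end{theorem}

\subsection{}
We prove this by deforming all families of complexes at once. From now on, assume that there is a non-trivial character $\psi:\mathbb F_p\to\Lambda^\times$; for Theorem \ref{intro:rel} this is achieved by enlarging $\Lambda$. Fix a morphism $X\to B$. For a $B$-scheme $S$, let $\D_X(S)$ be the stable $\infty$-category of constructible complexes of finite tor-dimension on $X_S$ which are ULA over $S$. Let $\Phi$ be an additive invariant of stable $\infty$-categories commuting with filtered colimits, such as algebraic $K$-theory or Hochschild homology.

\begin{theorem}[Theorem \ref{thm:Phi} and Corollary \ref{cor:assembly}]\label{intro:assembly}
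The inclusion of the complexes with fibrewise finite support into $\D_X$ induces an $h$-motivic equivalence after applying $\Phi$. If $X$ is proper over $B$, the assembly map
\[
\Sigma^\infty_+X\otimes\Phi(\Lambda)\longrightarrow\Phi(\D_X)
\]
is an $h$-motivic equivalence.
\end{theorem}

This classifies characteristic classes. For proper $X$ and any $\A^1$-invariant $h$-hypersheaf of spectra $T$, a morphism $K(\D_X)\to T$ is the same as a map of spectra $K(\Lambda)\to T(X)$.

\subsection{}
On Grothendieck groups, the same deformation recovers algebraic cycles. Take $B=\Spec k$, let $\bK_X$ be the $h$-sheaf associated with $S\mapsto K_0(\D_X(S))$, and let $C_\ast\bK_X$ be its Suslin complex.

\begin{theorem}[Theorem \ref{thm:DT}]\label{intro:DT}
The complex $C_\ast\bK_X[1/p]$ is Voevodsky's motive with compact support $M^c(X)[1/p]$. In particular, for all $n\geq0$,
\[
H_n(\bK_X(\Delta^\bullet))[1/p]\simeq{\rm CH}_0(X,n)[1/p].
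\]
\end{theorem}

In degree zero, we need neither to sheafify nor to invert $p$. Write $\Psi_0$ and $\Psi_\infty$ for the nearby cycles at the points $0$ and $\infty$ of $\PP^1_t$.

\begin{theorem}[Theorem \ref{thm:class}]\label{intro:class}
Let $k$ be algebraically closed and $X$ a separated $k$-scheme of finite type. There is an exact sequence
\[
K_0(X_{k(t)},\Lambda)\xrightarrow{\ \Psi_0-\Psi_\infty\ }K_0(X,\Lambda)\xrightarrow{\ c_X\ }{\rm CH}_0(X)\longrightarrow0,
\]
in which $c_X(\Lambda_x)=[x]$ for every closed point $x$. If $X$ is quasi-projective, then $c_X=cc_X$.
\end{theorem}

Thus every additive invariant of sheaves which is preserved by specialization over $\PP^1$ factors through the characteristic class.

\subsection{}
The deformation $\F\otimes\LL(tg)$ is due to Laumon \cite{Lau87}, and it underlies the cohomological Milnor formula of \cite{YZ}. The idea of refining characteristic classes to maps out of a $K$-theory spectrum is Beilinson's \cite{Bei07}, in the real analytic setting.

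The closest earlier work is Abe's. He introduced the presheaf of flat \'etale systems, of which $\bK_X$ is a variant. He proved that finitely many successive deformations bring any section to support dimension zero \cite{Abe2}, and deduced that maps to motivic Borel--Moore homology extend uniquely from the sections of dimension zero \cite{Abe1}. Theorem \ref{intro:DT} sharpens this extension theorem and is close to it. With $p$ inverted, the existence of $c_X$ and its compatibility with nearby cycles are also due to him.

The main new points here are the passage from Grothendieck classes to complexes, the comparison with Verdier's trace, and the integral classification. The first is needed for the second. A section of $\bK_X$ is represented by a complex only after an alteration, whose degree may be divisible by $\ell$, so its trace is not defined a priori. Our geometric input, Proposition \ref{prop:move}, has a short valuative proof based on the work of Hansen and Scholze \cite{HS}; it does not use \cite{Abe2}. We prove nothing in mixed characteristic.

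\subsection{}
Section \ref{sec:fam} collects the properties of families of sheaves that we need. In Section \ref{sec:move} we show that a general Artin--Schreier twist lowers the dimension of the support along all valuations simultaneously. Theorems \ref{intro:assembly} and \ref{intro:DT} are proved in Section \ref{sec:mot}, Theorem \ref{intro:rel} in Section \ref{sec:rel}, and Theorem \ref{intro:class} in Section \ref{sec:class}.

\subsection*{Notation and Conventions}
\begin{enumerate}
\item $B$ is a separated $k$-scheme of finite type, $\Sch_B$ is the category of separated $B$-schemes of finite type, and $f:X\to B$ is an object of $\Sch_B$.
\item Functors are derived. The support of a complex is the constructible set of points with non-zero stalk. We write $K_0(Y,\Lambda)$ for the Grothendieck group of $\Dctf(Y,\Lambda)$.
\item $\LL(g)$ is the pull-back by a function $g$ of the Artin--Schreier sheaf attached to $\psi$.
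\item Abelian groups are regarded as spectra, and $\map$ denotes a mapping spectrum.
\end{enumerate}

\section{Families of constructible sheaves}\label{sec:fam}

\subsection{}
We define $\D_X(S)$ as in the introduction for every quasi-compact and quasi-separated $B$-scheme $S$. For $d\geq0$, let $\D_X^d(S)$ be the thick subcategory of complexes whose support has fibres of dimension $\leq d$ over $S$.

A \emph{test ring} is a valuation ring $V$ over $B$ with algebraically closed fraction field; fields are allowed. Its fraction field and residue field are denoted by $K$ and $\kappa$. We write $V\to S$ for a $B$-morphism $\Spec V\to S$. We use two results of Hansen and Scholze \cite[Proposition 3.7 and Theorem 4.1]{HS}.
\begin{itemize}
\item[(H1)] The functor $\D_X$ takes cofiltered limits with affine transition maps to colimits.
\item[(H2)] Let $Y$ be a separated scheme of finite presentation over a test ring $V$. Restriction along $j:Y_K\to Y$ is an equivalence from the ULA complexes on $Y$ to $\Dctf(Y_K,\Lambda)$, with inverse $j_\ast$.
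\end{itemize}
In particular, the nearby cycles functor $\Psi_V:\D_X(K)\simeq\D_X(V)\to\D_X(\kappa)$ commutes with extensions of $V$. Both statements remain true for $\D^d_X$. Indeed, the fibre dimension of a constructible set is a constructible function, and taking closures over a valuation ring does not increase fibre dimensions \cite[14.3.10]{EGA}.

\subsection{}
The stalk at $V$ of a presheaf $P$ on $\Sch_B$ is $\colim_{V\to T}P(T)$. Test rings form a conservative family of points for the $h$-topology \cite{GK15}. Hence test rings lift along $h$-covers, and a family of morphisms along which all test rings lift contains a finite $h$-cover. Moreover, a stalkwise equivalence of presheaves of spectra becomes an equivalence of $h$-hypersheaves.

Let $\tau$ be $h$ or $cdh$. A presheaf of spectra $T$ on $\Sch_B$ is \emph{$\tau$-local} if it is an $\A^1$-invariant $\tau$-hypersheaf. A morphism is a \emph{$\tau$-motivic equivalence} if $\map(-,T)$ inverts it for every $\tau$-local $T$.

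\begin{lemma}\label{lem:ext}
Let $Y\in\Sch_B$, let $Y^\circ\subseteq Y$ be open and let $\G\in\D^d_X(Y^\circ)$. There are an $h$-cover $M\to Y$ and an object of $\D_X^d(M)$ whose restriction to $M^\circ=M\times_YY^\circ$ is the pull-back of $\G$.
\end{lemma}

\begin{proof}
Let $V\to Y$ be a test ring. The inverse image of $Y^\circ$ is either empty or the spectrum of a test ring with the same fraction field. So the pull-back of $\G$ extends over $V$, by (H2). By (H1), it extends over some $T\in\Sch_Y$ through which $V$ factors. Finitely many such $T$ form an $h$-cover of $Y$.
\end{proof}

\begin{definition}
A \emph{virtual family} over $S\in\Sch_B$ is a collection of classes $a_s\in K_0(X_s,\Lambda)$, indexed by the points $s$ of $S$ with values in algebraically closed fields. It is required to be compatible with field extensions and to satisfy $\Psi_V(a_K)=a_\kappa$ for every test ring $V\to S$. Virtual families form an $h$-sheaf $\bK_X$.
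\end{definition}

This definition follows those of relative cycles \cite{SV00} and flat \'etale systems \cite{Abe1}. For a closed immersion $i:Z\to X_s$, we put $a|_Z=i_\ast i^\ast a$, and say that $a$ is supported on $Z$ if $a=a|_Z$. The group $K_0(\D^d_X(s))$ is the subgroup of classes supported in dimension $\leq d$. Replacing $K_0(X_s,\Lambda)$ in the definition by
\[
K_0(\D_X^d(s))\qquad\text{or}\qquad K_0(\D^d_X(s))/K_0(\D_X^{d-1}(s))\quad(d\geq1),
\]
we obtain $h$-sheaves $\bK_X^d$ and $\bQ^d_X$ respectively. Let $\bK^\fin_X(S)\subseteq\bK^0_X(S)$ consist of the families supported on a closed subset of $X_S$ which is quasi-finite over $S$.

Every point of an integral scheme is the centre of a valuation of its function field with algebraic residue extension. So a section of any of these presheaves over an integral scheme is determined by its geometric generic value.

\begin{lemma}\label{lem:flat}
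Let $S\in\Sch_B$ be integral with function field $E$, and let $a\in K_0(\D^d_X(\bar E))$ be invariant under $\Aut(\bar E/E)$. There is a proper birational morphism $S'\to S$ such that $a$ extends to a section of $\bK^d_X(S')$. This section is $h$-locally the class of an object of $\D^d_X$.
\end{lemma}

\begin{proof}
Represent $a$ by a complex $\G$. By (H1), it spreads out to a dense open subset of a finite cover of $S$. Apply Lemma \ref{lem:ext}, and refine the resulting $h$-cover by a Zariski cover of an alteration $M\to S$ \cite[Theorem 3.1.9]{Voe96}. By flattening, we may assume that $M$ is the normalization of a normal modification $S'$ of $S$ in a finite normal extension $E'/E$.

Zariski-locally on $M$, we have objects of $\D^d_X$ with generic class $a$. Their classes glue to a section of $\bK^d_X(M)$, which is invariant under $\Aut(E'/E)$; both facts are checked at the generic point. This group acts transitively on the geometric fibres of $M\to S'$, and test rings lift from $S'$ to $M$. Hence the section descends to $S'$.
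\end{proof}

Together with (H1), the lemma shows that $\bK_X$ is the $h$-sheafification of $S\mapsto K_0(\D_X(S))$.

\begin{lemma}\label{lem:exact}
Let $Z\subseteq X$ be closed with complement $U$. The following sequences become exact after $cdh$-sheafification:
\[
0\to\bK^d_Z\to\bK^d_X\to\bK^d_U\to0,\qquad
0\to\bK^{d-1}_X\to\bK^d_X\to\bQ^d_X\to0,\qquad
0\to\bK_X^\fin\to\bK^0_X\to0.
\]
\end{lemma}

\begin{proof}
Only surjectivity needs proof. By noetherian induction, it suffices to lift a section over an integral scheme after a proper birational base change. For the third sequence, flatten the closure of the generic support. For the first two, Lemma \ref{lem:flat} reduces us to finding an invariant lift of the generic value. In the first case, take the extension by zero. In the second, choose any lift $a$. Its orbit is finite, so all the classes $\sigma a-a$ are supported on one closed subset $Y$ of dimension $<d$ defined over $E$. Then $a-a|_Y$ is an invariant lift.
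\end{proof}

\section{Deformation by Artin--Schreier sheaves}\label{sec:move}

\subsection{}
Let $J$ be a finite set of positive integers prime to $p$. For $w=(w_j)_{j\in J}$ we put $w(x)=\sum_{j\in J}w_jx^j$. We first show that, at a given point, only finitely many leading terms of a twist can give non-zero nearby cycles.

\begin{lemma}\label{lem:finite}
Let $V$ be a test ring, $\G\in\D_X(K)$ and $t\in K\setminus V$. Let $x$ be a regular function on $X$, and let $y\in X_\kappa$ be a point at which the value of $x$ is transcendental over $\kappa$. Then the set
\[
\{\,w\in V^J\;:\;\Psi_V(\G\otimes\LL(tw(x)))_{\bar y}\neq0\,\}
\]
has finite image in $\kappa^J$.
\end{lemma}

\begin{proof}
The morphism $x:X_V\to\A^1_V$ sends $y$ to the generic point of the special fibre. Let $O$ be the strict henselization of $\A^1_V$ at the image of $\bar y$. It is a valuation ring with the same value group as $V$ and with residue field $\kappa(x)^{\rm sep}$. Thus $E=O\otimes_VK$ is its fraction field. As the value group is divisible, $\Gamma=\Aut(\bar E/E)$ is a pro-$p$ group.

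Let $\bar O$ be the valuation ring of $\bar E$. The complex
\[
P=R\Gamma\bigl((X_V)_{(\bar y)}\otimes_O\bar E,\G\bigr)
\]
is a stalk of the nearby cycles of $\G$ on the $\bar O$-scheme $X_V\times_{\A^1_V}\Spec\bar O$. By (H2), the group $H^\ast(P)$ is finite. Let $\chi_w$ be the character of $\Gamma$ given by $\LL(tw(x))$. Since $\Gamma$ is pro-$p$, we have
\[
H^i\Psi_V(\G\otimes\LL(tw(x)))_{\bar y}=(H^i(P)\otimes\chi_w)^\Gamma.
\]
Distinct values of $\psi$ differ by units, so the eigenspaces of distinct characters $\chi_w$ form a direct sum. It remains to see that $\chi_w=\chi_{w'}$ implies $\bar w=\bar w'$.

Suppose that $t(w-w')(x)=z^p-z$ with $z\in E$ and that $\bar w\ne\bar w'$. Then $|z|^p=|t|>1$, so $(\bar w-\bar w')(x)$ is the $p$-th power of the residue of $z/t^{1/p}$. But this polynomial has non-zero derivative, because the elements of $J$ are prime to $p$. It is therefore not a $p$-th power in $\kappa(x)^{\rm sep}$.
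\end{proof}

\begin{proposition}\label{prop:move}
Assume given a quasi-finite $B$-morphism $(x_1,\dots,x_N):X\to\A^N_B$. Let $d\geq1$, $S\in\Sch_B$ and $\F\in\D^d_X(S)$. Choose $J$ with $|J|>\dim S$, and let $W$ be the affine space over $k$ of the polynomials
\[
g=w_1(x_1)+\dots+w_N(x_N),\qquad w_i=(w_{ij})_{j\in J}.
\]
Then there is a dense open subset $W^\circ\subseteq W$ with the following property. For every test ring $V$, every $B$-morphism $\Spec K\to S$, every $g\in W^\circ(V)$ and every $t\in K\setminus V$, we have
\begin{equation}\label{eq:move}
\Psi_V(\F_K\otimes\LL(tg))\in\D_X^{d-1}(\kappa).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1.} We first prove \eqref{eq:move} for $g\in W(V)$ such that the residues $\bar w_{ij}$ are algebraically independent over $k$. Suppose that it fails. Then the stalk is non-zero at a point $y\in X_\kappa$ whose closure has dimension $\geq d$.

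Let $K_1$ be the algebraic closure in $K$ of the residue field of the image of $\Spec K$ in $S$. Put $V_1=V\cap K_1$, with residue field $\kappa_1$. The closure of the support of $\F_{K_1}$ in $X_{V_1}$ has special fibre of dimension $\leq d$, and $y$ lies above it. Hence $y$ is the generic point of $Z_\kappa$ for an irreducible closed subset $Z\subseteq X_{\kappa_1}$ of dimension $d$. As $d\geq1$, some $x_i$ is non-constant on $Z$; say $i=1$.

Let $K_0$ be the algebraic closure in $K$ of $K_1(t,w_2,\dots,w_N)$, and put $V_0=V\cap K_0$, with residue field $\kappa_0$. The valuation of $K_0$ is non-trivial since $t\notin V$. Therefore
\[
{\rm trdeg}(\kappa_0/k)\leq{\rm trdeg}(K_0/k)-1\leq\dim S+(N-1)|J|<N|J|.
\]
The field $\kappa_0$ contains the coordinates of $\bar w_2,\dots,\bar w_N$. It follows that $\bar w_1\notin\kappa_0^J$.

Form the countably infinite tensor products
\[
R=V\otimes_{V_0}V\otimes_{V_0}\cdots,\qquad\bar R=\kappa\otimes_{\kappa_0}\kappa\otimes_{\kappa_0}\cdots.
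\]
Both are domains, because $V$ is flat over $V_0$ and the fields $K_0$ and $\kappa_0$ are algebraically closed. Choose a test ring $V'\supseteq R$ dominating the localization of $R$ at $\ker(R\to\bar R)$. We obtain local embeddings $\iota_1,\iota_2,\ldots$ of $V$ into $V'$ over $V_0$. The residues of the $\iota_m(w_1)$ are pairwise distinct, since $\bar w_1\notin\kappa_0^J$.

The complex $\G=\F_{K_0}\otimes\LL(t\sum_{i\geq2}w_i(x_i))$ is defined over $K_0$. The generic point $y'$ of $Z_{\kappa'}$ maps to $y$ under every $\iota_m$. As nearby cycles commute with extensions of test rings,
\[
\Psi_{V'}\bigl(\G_{K'}\otimes\LL(t\,\iota_m(w_1)(x_1))\bigr)_{\bar y'}\neq0\qquad\text{for all }m.
\]
This contradicts Lemma \ref{lem:finite}.

\emph{Step 2.} Choose a compactification $\bar S$ of $S$ over $B$. Apply Lemma \ref{lem:ext} to the complex $\F\otimes\LL(tg)$ and to
\[
Y^\circ=S\times W\times\A^1\subseteq Y=\bar S\times W\times\PP^1.
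\]
We get $M\to Y$ and an extension $\widetilde\G\in\D_X^d(M)$. Replace $M$ by the closure of $M^\circ$. Test rings over $Y$ with generic point in $Y^\circ$ still lift to $M$.

Let $M_{\rm bad}$ be the constructible set of points above $t=\infty$ at which the fibre of $\widetilde\G$ has support of dimension $d$. Each point of $M$ is the centre of a test ring with generic point in $M^\circ$. By Step 1, the image of $M_{\rm bad}$ in $W$ does not contain the generic point. Being constructible, it is not dense. The complement $W^\circ$ of its closure has the required property: the data in the statement define a morphism $V\to Y$, and this lifts to $M$ with closed point outside $M_{\rm bad}$.
\end{proof}

\section{Motivic homotopy type}\label{sec:mot}

\subsection{}
Let $\Phi$ be a functor from small idempotent complete $\Lambda$-linear stable $\infty$-categories to spectra, commuting with filtered colimits. It is \emph{additive} if it takes semiorthogonal decompositions to direct sums. We write $\Phi(\Lambda)$ for its value on perfect complexes of $\Lambda$-modules. We shall also need a non-additive $\Phi$, and for this we consider the following condition.
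\begin{itemize}
\item[(A)] There are an $h$-cover $B'\to B$ and a quasi-finite $B'$-morphism $X_{B'}\to\A^N_{B'}$ for some $N$.
\end{itemize}

\begin{theorem}\label{thm:Phi}
Assume that $X$ satisfies {\rm(A)} or that $\Phi$ is additive. Then
\[
\Phi(\D^0_X)\longrightarrow\Phi(\D_X)
\]
is an $h$-motivic equivalence of presheaves on $\Sch_B$.
\end{theorem}

\begin{proof}
In Steps 1--3 we assume that $X$ is quasi-finite over $\A^N_B$. Fix $d\geq1$ and let $L$ be the $h$-motivic localization. It suffices to prove that $LQ=0$, where $Q$ is the cofibre of $\Phi(\D_X^{d-1})\to\Phi(\D^d_X)$.

\emph{Step 1: an exhaustion.} Let $\alpha=(S,\F)$ with $S\in\Sch_B$ and $\F\in\D^d_X(S)$. For a test ring $V$, let $\mathcal A_\alpha(V)\subseteq\D^d_X(V)$ be the thick subcategory generated by $\D_X^{d-1}(V)$ and the pull-backs of $\F$ along all $V\to S$. For a $B$-scheme $T$, let $\mathcal A_\alpha(T)\subseteq\D^d_X(T)$ consist of the objects whose pull-back along every $V\to T$ lies in $\mathcal A_\alpha(V)$.

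By (H1), the stalk of $\mathcal A_\alpha$ at $V$ is a thick subcategory of $\mathcal A_\alpha(V)$. It contains the generators, so it equals $\mathcal A_\alpha(V)$. The subpresheaves $\mathcal A_\alpha$ form a directed set with union $\D^d_X$. Hence
\[
Q=\colim_\alpha Q_\alpha,\qquad Q_\alpha={\rm cofib}\bigl(\Phi(\D^{d-1}_X)\to\Phi(\mathcal A_\alpha)\bigr).
\]

\emph{Step 2: the homotopy.} Fix $\alpha$. Choose a closed point $g$ of the open set $W^\circ$ of Proposition \ref{prop:move}, with residue field $k'$. Put $P=B_{k'}\times\PP^1_t$. For a $P$-scheme $T$, let $T_\infty$ be the fibre at $t=\infty$ and $T^\circ$ its complement. Define
\[
\mathcal C(T)=\bigl\{\G\in\D^d_X(T)\;:\;\G|_{T_\infty}\in\D^{d-1}_X(T_\infty),\ \ \G|_{T^\circ}\otimes\LL(-tg)\in\mathcal A_\alpha(T^\circ)\bigr\}.
\]
Let $R$ be the cofibre of $\Phi(\D^{d-1}_X)\to\Phi(\mathcal C)$ on $\Sch_P$, and put $R^\circ(T)=R(T^\circ)$.

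We claim that $R\to R^\circ$ is a stalkwise equivalence. By (H1) and Step 1, its stalk at $V\to P$ is $R(V)\to R(V^\circ)$. If $V^\circ$ is empty, then $\mathcal C(V)=\D^{d-1}_X(V)$ and both sides vanish. Otherwise (H2) identifies $\D^i_X(V)$ with $\D^i_X(V^\circ)$ for all $i$, and we must check that every object of $\mathcal C(V^\circ)$ lies in $\D_X^{d-1}$ over $V_\infty$. It suffices to do so for generators. For those of $\D^{d-1}_X$ it is clear. For the twists of the pull-backs of $\F$, it is Proposition \ref{prop:move} applied to the localizations of $V$ at the points of $V_\infty$.

Next, apply Lemma \ref{lem:ext} to $\F\otimes\LL(tg)$ and to $S_{k'}\times\A^1\subseteq\bar S_{k'}\times\PP^1$, where $\bar S$ is a compactification of $S$ over $B$. We obtain a pair $(M,\widetilde\G)$. Let $\beta$ be its disjoint union with $\alpha$. Then $\mathcal C\subseteq\mathcal A_\beta$. Indeed, let $V\to P$ have $V^\circ\ne\emptyset$, and let $s:\Spec K\to S$ be a $B$-morphism. The point $(s,t)$ extends to a $V$-point of $\bar S_{k'}\times\PP^1$, which lifts to $M$. So the generator $\F_s\otimes\LL(tg)$ of $\mathcal C(K)$ is the generic fibre of an object of $\mathcal A_\beta(V)$, and we conclude by (H2).

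Twisting by $\LL(tg)$ identifies $\mathcal A_\alpha(T^\circ)$ with $\mathcal C(T^\circ)$ and preserves $\D_X^{d-1}(T^\circ)$. We thus have morphisms of presheaves on $\Sch_P$
\[
Q_\alpha\xrightarrow{\ \otimes\LL(tg)\ }R^\circ\longleftarrow R\longrightarrow Q_\beta.
\]
Since the middle one is a stalkwise equivalence, they define a morphism $Q_\alpha\to LQ_\beta$ on $\Sch_P$. At $t=0$ it is the natural morphism. At $t=\infty$ it is zero, because $R$ and $R^\circ$ vanish there. Both points lie in $\PP^1\setminus\{1\}\simeq\A^1$. Therefore the composition
\begin{equation}\label{eq:null}
Q_\alpha\longrightarrow LQ_\beta\longrightarrow LQ_\beta(-\otimes_kk')
\end{equation}
is zero on $\Sch_B$.

\emph{Step 3: descent to $k$.} If $k$ is infinite, take $k'=k$. If $k$ is finite, take two closed points of $W^\circ$ of coprime degrees and one $\beta$ which works for both. For an \'etale sheaf of spectra, restriction to $k'$ followed by transfer is \'etale-locally multiplication by $[k':k]$. An integral combination of the two resulting endomorphisms of $LQ_\beta$ is thus an automorphism, and by \eqref{eq:null} it kills $Q_\alpha\to LQ_\beta$.

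In both cases, for every $\alpha$ some transition map $LQ_\alpha\to LQ_\beta$ is zero. The ind-object $(LQ_\alpha)$ is then zero, and so is its colimit $LQ$.

\emph{Step 4: the general cases.} Now let $Q$ denote the cofibre of the morphism in the theorem, and let $T$ be $h$-local. The presheaf $S\mapsto\map(Q|_{\Sch_S},T|_{\Sch_S})$ is an $h$-sheaf. Under (A), Steps 1--3 show that it vanishes on the \v Cech nerve of $B'\to B$. Hence it vanishes on $B$.

Finally, let $\Phi$ be additive. Choose a non-empty affine open $U\subseteq X$ with complement $Z$. By (H2), the sequence $\D_Z\to\D_X\to\D_U$ is stalkwise a semiorthogonal decomposition, and the same holds for $\D^0$. Applying $\Phi$ gives stalkwise cofibre sequences. Since $U$ satisfies (A), the assertion follows by noetherian induction on $X$.
\end{proof}

\begin{corollary}\label{cor:assembly}
Let $\Phi$ be additive and $X$ proper over $B$. Push-forward of constant complexes along the diagonal gives a map $\Phi(\Lambda)\to\Phi(\D_X(X))$. The corresponding morphism $\Sigma^\infty_+X\otimes\Phi(\Lambda)\to\Phi(\D_X)$ is an $h$-motivic equivalence.
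\end{corollary}

\begin{proof}
It factors through $\Phi(\D^0_X)$. The category $\D^0_X(V)$ is the direct sum of copies of the category of perfect complexes, indexed by $X(K)=X(V)$. So the morphism to $\Phi(\D^0_X)$ is a stalkwise equivalence, and Theorem \ref{thm:Phi} applies.
\end{proof}

\subsection{}
To reach Chow groups, we must replace the $h$-topology by the $cdh$-topology. This is possible for virtual families. For an abelian presheaf $P$, we put $C_nP(S)=P(S\times\Delta^n)$.

\begin{lemma}\label{lem:Q}
Assume that $X$ is quasi-finite over $\A^N_B$ and that $d\geq1$. Then $C_\ast\bQ^d_X(S)$ is acyclic for every $S\in\Sch_B$.
\end{lemma}

\begin{proof}
For $g\in k[x_1,\dots,x_N]$, let $\bQ_g(T)\subseteq\bQ^d_X(T)$ consist of the sections $q$ such that $\Psi_V(q_K\otimes\LL(tg))=0$ for all $V\to T$ and all $t\in K\setminus V$. This is a subpresheaf. For $q\in\bQ_g(T)$, the formula
\begin{equation}\label{eq:H}
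H(q)_{(s,t)}=q_s\otimes\LL(tg)\quad(t\neq\infty),\qquad H(q)_{(s,\infty)}=0
\end{equation}
defines a section of $\bQ^d_X(T\times\PP^1)$. Indeed, compatibility with $\Psi_V$ holds for $t\in V$ because $\LL(tg)$ is then locally constant on $X_V$, and for $t\in K\setminus V$ by the definition of $\bQ_g$. So $H$ is an $\A^1$-homotopy from the inclusion $\bQ_g\to\bQ^d_X$ to zero. The map $C_\ast\bQ_g\to C_\ast\bQ^d_X$ is therefore zero on homology.

Let $q\in C_n\bQ^d_X(S)$ be a cycle. By Lemmas \ref{lem:flat} and \ref{lem:exact}, it is represented by a complex on an $h$-cover of $S\times\Delta^n$. Apply Proposition \ref{prop:move} to this complex. If $k$ is infinite, then $q$ lies in $\bQ_g$ for any $g\in W^\circ(k)$, so it is a boundary. If $k$ is finite, it becomes a boundary over two extensions of coprime degrees, and we conclude by summing over conjugates.
\end{proof}

\begin{theorem}\label{thm:DT}
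\begin{itemize}
\item[(1)] The inclusion $\bK_X^\fin\to\bK_X$ is a $cdh$-motivic equivalence on $\Sch_B$.
\item[(2)] Let $B=\Spec k$. There is a quasi-isomorphism
\[
M^c(X)[1/p]=C_\ast z_{\rm equi}(X,0)[1/p]\longrightarrow C_\ast\bK_X[1/p]
\]
of complexes of Zariski sheaves with transfers on smooth $k$-schemes. In particular, $H_n(\bK_X(\Delta^\bullet))[1/p]\simeq{\rm CH}_0(X,n)[1/p]$.
\end{itemize}
\end{theorem}

\begin{proof}
(1) Call an abelian presheaf negligible if it is $cdh$-motivically equivalent to zero. This class satisfies two-out-of-three in short exact sequences. It contains the presheaves with zero $cdh$-sheafification and those with acyclic Suslin complex. By Lemmas \ref{lem:exact} and \ref{lem:Q}, it contains $\bK_U/\bK^0_U$ for affine $U$. The first sequence of Lemma \ref{lem:exact} and noetherian induction show that it contains $\bK_X/\bK^0_X$. The third sequence shows that it contains $\bK_X/\bK^\fin_X$.

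(2) All the presheaves just used have compatible transfers. Let $\gamma$ be a finite correspondence from $S$ to $T$, with fibre $\sum n_i[t_i]$ at a geometric point $s$. Put $(\gamma^\ast a)_s=\sum n_ia_{t_i}$. This is compatible with specialization, because the points $t_i$ extend over test rings.

We use the following theorem of Kelly \cite[Theorem 5.3.1]{Kel}, which removes resolution of singularities from \cite[Theorem 5.5]{FV00}: if a presheaf with transfers $P$ on $\Sch_k$ has zero $cdh$-sheafification, then $C_\ast P[1/p]$ is Zariski-locally acyclic on smooth schemes. The argument of (1) can thus be repeated with this local acyclicity as the meaning of negligible. It shows that $C_\ast\bK^\fin_X[1/p]\to C_\ast\bK_X[1/p]$ is a quasi-isomorphism.

Let $S$ be smooth. Taking ranks at the generic points embeds $\bK^\fin_X(S)[1/p]$ into $z_{\rm equi}(X,0)(S)[1/p]$. Conversely, every such cycle is a relative cycle, whose fibres are computed by specialization along valuations \cite[3.3 and 3.4]{SV00}. These fibres form a virtual family. So the two presheaves with transfers agree. The last assertion is the comparison of $M^c(X)[1/p]$ with higher Chow groups \cite[Chapter 5]{Kel}.
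\end{proof}

\section{Relative characteristic class}\label{sec:rel}

\subsection{}
Let ${\rm DM}(S)$ be the category of $cdh$-motives with coefficients in $\mathbb Z[1/p]$. It has the six operations and an \'etale realization commuting with them \cite{CD15,CD16}. For $u:Y\to S$ in $\Sch_B$, put
\[
\bH(Y/S)=\map_{{\rm DM}(S)}(u_!\mathbf 1,\mathbf 1),\qquad\bT(Y/S)=\map_{D(S,\Lambda)}(u_!\Lambda,\Lambda).
\]
Their groups $\pi_0$ are $H_0^{\rm BM}(Y/S)$ and $H^0(Y,\mathcal K_{Y/S})$. If $S$ is smooth of pure dimension $r$, then $\pi_n\bH(Y/S)={\rm CH}_r(Y,n)[1/p]$, and the realization $\rho$ induces the cycle class map on $\pi_0$.

The presheaf $\bH_X:S\mapsto\bH(X_S/S)$ is $cdh$-local. The presheaf $\bT_X:S\mapsto\bT(X_S/S)$ is $h$-local, by homotopy invariance and descent for constructible complexes \cite[Theorem 2.2]{HS}. Put
\[
\bH_X^\fin(S)=\colim_Z\bH(Z/S),\qquad\bT^\fin_X(S)=\colim_Z\bT(Z/S),
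\]
where $Z$ runs through the closed subsets of $X_S$ which are quasi-finite over $S$. The next lemma is a form of Abe's trace formalism in relative dimension zero \cite{Abe3}.

\begin{lemma}\label{lem:qf}
We have $\pi_n\bH^\fin_X=0$ for $n>0$, and restriction to geometric fibres gives an isomorphism $\pi_0\bH^\fin_X\simeq\bK^\fin_X[1/p]$.
\end{lemma}

\begin{proof}
Fix $Z$ quasi-finite over $S$. We compare $\bH(Z/S)$ with the virtual families supported on $Z$. Suppose first that $S$ is smooth and connected of dimension $r$. Since $\dim Z\leq r$, the group ${\rm CH}_r(Z,n)$ vanishes for $n>0$ and is the group of cycles on the generic fibre for $n=0$. After pull-back to a suitable smooth alteration $S'$, any class is a combination of classes of components mapping isomorphically onto open subschemes of $S'$. Hence its fibres form a virtual family. A virtual family is determined by its generic value, so both assertions follow.

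In general, localize at a prime $q\neq p$. By Gabber's alteration theorem, $S$ has a hypercover by smooth schemes in the $qdh$-topology, and motives with $\mathbb Z_{(q)}$-coefficients satisfy descent for it \cite{Kel,CD15}. Virtual families form an $h$-sheaf. The descent spectral sequence now reduces both assertions to the smooth case.
\end{proof}

\begin{definition}[{cf. \cite{Abe1}}]\label{def:cc}
Lemma \ref{lem:qf} gives morphisms $\bK_X^\fin\to\bH^\fin_X\to\bH_X$. By Theorem \ref{thm:DT}(1), their composition extends, uniquely up to homotopy, to a morphism
\[
cc:\bK_X\longrightarrow\bH_X.
\]
For $\F\in\D_X(B)$, we denote the image of its class by $cc_{X/B}(\F)\in H^{\rm BM}_0(X/B)$.
\end{definition}

The morphism $cc$ commutes with base change, proper push-forward and restriction to open subschemes of $X$. Indeed, by Theorem \ref{thm:DT}(1) this may be checked on $\bK_X^\fin$, where it follows from Lemma \ref{lem:qf}.

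If $\Lambda$ has no character $\psi$, we define $cc_{X/B}(\F)$ after extending scalars to a local factor $\Lambda'$ of $\Lambda[z]/(1+z+\dots+z^{p-1})$. The module $\Lambda$ is a direct summand of $\Lambda'$, so extension of scalars is injective on $H^0(X,\mathcal K_{X/B})$. We may therefore continue to assume that $\psi$ exists.

\subsection{}
Let $\M_X(S)$ and $\M^0_X(S)$ be the $\infty$-groupoids of objects of $\D_X(S)$ and $\D^0_X(S)$.

The support of $\F\in\D_X^0(S)$ is closed, and hence is a closed subset quasi-finite over $S$. To see this, realize a specialization of points of $X_S$ by a test ring $V\to X_S$. By (H2), we have $\F_V=j_\ast\F_K$. The complex $\F_K$ is a direct sum of skyscrapers, and $j_\ast$ takes the summand at the given point to a constant complex on the given section. So the support is stable under specialization, and it is constructible.

\begin{lemma}\label{lem:C}
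There is a morphism of presheaves $C:\Sigma^\infty_+\M_X\to\bT_X$ sending $\F\in\D_X(S)$ to $C_{X_S/S}(\F)$. Its restriction to $\M^0_X$ factors through $\bT^\fin_X$.
\end{lemma}

\begin{proof}
Let $I$ be the $\infty$-category of elements $(S,\F)$ of $\M_X$. For $Y\in\Sch_B$, let $D(Y_I)$ be the limit over $I^{\rm op}$ of the $\infty$-categories $\Dctf(Y_S,\Lambda)$. Tensor products, pull-backs and $!$-push-forwards act termwise on these limits. A morphism $\Sigma^\infty_+\M_X\to\bT_X$ is the same as a morphism $f_!\Lambda\to\Lambda$ in $D(B_I)$.

Let $\F\in D(X_I)$ be the tautological object, and consider the functors
\[
f_!(\F\otimes-):D(X_I)\to D(B_I),\qquad{\rm pr}_{1!}({\rm pr}_2^\ast\F\otimes-):D((X\times_BX)_I)\to D(X_I).
\]
Since $\F$ is termwise ULA, their termwise right adjoints are $D\F\otimes f^\ast(-)$ and $(-)\boxtimes D\F$, where $D\F$ is the relative Verdier dual. These commute with base change; see \cite[Proposition 2.5 and Theorem 2.16]{LZ22} and \cite[Proposition 3.4]{HS}. So they define right adjoints on the limits \cite[4.7.4.18]{HA}.

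The counit of the first adjunction gives $f_!(\F\otimes D\F)\to\Lambda$. Let $\delta$ be the diagonal. By the second adjunction, the identity of $\F$ gives $\delta_!\Lambda\to\F\boxtimes D\F$, and hence $\Lambda\to\F\otimes D\F$. We define $C$ to be the composition
\[
f_!\Lambda\longrightarrow f_!(\F\otimes D\F)\longrightarrow\Lambda.
\]
Termwise, this is the definition of the characteristic class in \cite[Section 3]{YZ}. Over $\M^0_X$, the supports $Z$ of the complexes are closed, quasi-finite and compatible with base change. The morphism $\Lambda\to\F\otimes D\F$ then factors uniquely through $\Lambda_Z$, which gives the last assertion.
\end{proof}

The following lemma will reduce the main theorem to condition (A), at the price of making the base singular.

\begin{lemma}\label{lem:axes}
Let $Z_0,Z_1\subseteq X$ be disjoint closed subsets and let $\Sigma=L_0\cup L_1\subseteq\A^2$ be the union of the axes. Put
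\[
B'=B\times\Sigma,\qquad X'=(X\times\Sigma)\setminus\bigl((Z_0\times L_0)\cup(Z_1\times L_1)\bigr).
\]
Then base change followed by restriction is injective from $\pi_0\bT(X/B)$ to $\pi_0\bT(X'/B')$.
\end{lemma}

\begin{proof}
Scaling contracts $\Sigma$. So $\bT(X/B)\to\bT(X\times\Sigma/B')$ is an equivalence, and restriction to any rational point of $\Sigma$ is an inverse. The kernel of the restriction to $X'$ is generated by the images of the groups $\pi_0\bT(Z_i\times L_i/B')$. The $i$-th image vanishes at a rational point of $\Sigma\setminus L_i$, and is therefore zero.
\end{proof}

\begin{theorem}\label{thm:rel}
For every $X\in\Sch_B$ and every $\F\in\D_X(B)$, we have $C_{X/B}(\F)=\rho(cc_{X/B}(\F))$.
\end{theorem}

\begin{proof}
Assume first that $X$ satisfies (A). We show that $C$ is homotopic to the composition
\[
C':\Sigma^\infty_+\M_X\longrightarrow\bK_X\xrightarrow{\ cc\ }\bH_X\xrightarrow{\ \rho\ }\bT_X.
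\]
Apply Theorem \ref{thm:Phi} to the functor taking a category to the suspension spectrum of its $\infty$-groupoid of objects. As $\bT_X$ is $h$-local, it suffices to compare $C$ and $C'$ on $\M^0_X$. There both factor through $\bT^\fin_X$, by Lemma \ref{lem:C} and by the definition of $cc$.

For a quasi-finite $u:Z\to S$, the complex $u_!\Lambda$ is a sheaf. Hence $\pi_n\bT^\fin_X=0$ for $n>0$, and a morphism $\Sigma^\infty_+\M^0_X\to\bT^\fin_X$ is determined by its effect on $\pi_0$. Moreover, a morphism of constructible sheaves $u_!\Lambda\to\Lambda$ is determined by its stalks at the closed points of $S$. At such a point, both classes are the sum of the points of the support, weighted by the ranks of the stalks. Thus $C\simeq C'$.

In general, consider a decomposition $B=B_0\cup B_1$ into closed subsets with the following properties: $X_{B_0}$ satisfies (A) over $B_0$, and $X_{B_1}$ is the union of $m$ open subsets $U_1,\dots,U_m$ which are quasi-finite over affine spaces over $B_1$. Such a decomposition exists, with $B_0$ empty. We argue by induction on $m$. If $m\leq1$, then $X$ satisfies (A), since a finite closed cover is an $h$-cover. If $m\geq2$, apply Lemma \ref{lem:axes} to
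\[
Z_0=X_{B_1}\setminus U_1,\qquad Z_1=X_{B_1}\setminus(U_2\cup\dots\cup U_m).
\]
Both classes commute with base change and with restriction to open subschemes, so it suffices to treat $X'/B'$. Over $B_1\times L_0$, the scheme $X'$ is contained in $U_1\times L_0$. Hence it satisfies (A) over $(B_0\times\Sigma)\cup(B_1\times L_0)$. Over $B_1\times L_1$, it is covered by the inverse images of $U_2,\dots,U_m$. The induction hypothesis applies.
\end{proof}

\section{Application: classification up to deformation}\label{sec:class}

\subsection{}\label{s:N}
In this section $k$ is algebraically closed and $B=\Spec k$. We regard zero-cycles as classes of skyscraper sheaves, so that $Z_0(X)\subseteq K_0(X,\Lambda)$. For $b\in\bK_X(\PP^1)$, put $\partial b=b_0-b_\infty$. Consider the subgroups
\[
N=(\Psi_0-\Psi_\infty)K_0(X_{k(t)},\Lambda),\qquad N^d=\partial\bK^d_X(\PP^1),\qquad N^\infty=\bigcup\nolimits_dN^d
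\]
of $K_0(X,\Lambda)$. They are preserved by proper push-forward and by restriction to open subschemes. By Lemma \ref{lem:flat}, every invariant class over $\overline{k(t)}$ extends to $\PP^1$. In particular, $N\subseteq N^\infty$.

The group $\bK^0_X(\PP^1)$ is generated by the families $b$ with generic value $\Lambda_Y$, where $Y\subseteq X\times\PP^1$ is an integral curve dominating $\PP^1$. Write $t=v^{p^i}$ in $k(Y)$, with $v$ separating. Then $\partial b$ is the image of ${\rm div}(v)$ in $Z_0(X)$. It follows that $N^0$ is the group of zero-cycles rationally equivalent to zero, and that $N^0\subseteq N$.

The proof of the next proposition adapts the fibration method of \cite{YZ}.

\begin{proposition}\label{prop:pencil}
If $X$ is quasi-projective and $\F\in\Dctf(X,\Lambda)$, then $[\F]\equiv cc_X(\F)$ modulo $N$.
\end{proposition}

\begin{proof}
After extending by zero, we may assume that $X$ is closed in $P=\PP^n$. We use induction on $n$, the case $n=0$ being clear. Choose a general pencil of hyperplanes with axis $A$. Let $\pi:\widetilde P\to P$ be the blow-up of $A$ and $u:\widetilde P\to\PP^1$ the fibration, with a coordinate such that $H=u^{-1}(\infty)$ is a general member.

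The incidence variety in $P\times P^\vee$ is $\PP(T^\ast P)$, and $\widetilde P$ is the inverse image of a line of $P^\vee$. The singular support $SS(\F)$ has pure dimension $n$ \cite{Bei16}. By a dimension count, the set $\Xi=\PP(SS(\F))\cap\widetilde P$ is finite and avoids $\pi^{-1}(A)$ and $u^{-1}(\infty)$, and the immersions of $H$ and $A$ are properly $SS(\F)$-transversal. Outside $\Xi$, the complex $\pi^\ast\F$ is ULA over $\PP^1$ \cite[Theorem 3.2]{Bei16}. Put
\[
z=-\sum_{x\in\Xi}{\rm dimtot}\,\phi_x(\F,u)\cdot[x],
\]
where $\phi$ denotes vanishing cycles. By the induction hypothesis, it suffices to prove
\begin{align}
[\F]-2[\F|_H]+[\F|_A]&\equiv z\pmod N,\label{eq:sheafside}\\
cc_X(\F)-2\,cc_X(\F|_H)+cc_X(\F|_A)&=z\quad\text{in }{\rm CH}_0(X).\label{eq:cycleside}
\end{align}

Let $\mathcal E$ be the extension by zero of $\LL(tu)$ to $\PP^1_{k(t)}$, and put $\G=\pi^\ast\F\otimes u^\ast\mathcal E$. The Euler characteristic of $\mathcal E$ is zero, and so are those of its nearby cycles. On $\A^1$ we have $\Psi_0\mathcal E=\Lambda$, and $\Psi_\infty\mathcal E=0$ by \cite[1.3.1.2]{Lau87}. The stalks at $u=\infty$ therefore have ranks $-1$ and $0$ respectively. Outside $\Xi$, local acyclicity gives $\Psi\G=\pi^\ast\F\otimes u^\ast\Psi\mathcal E$. At $x\in\Xi$, the stalk of $\Psi_0\G$ is $\F_x$. That of $\Psi_\infty\G$ has rank $-{\rm dimtot}\,\phi_x(\F,u)$, by Laumon's computation in the form given by Abe (see \cite[6.4]{YZ}). Hence
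\[
[\Psi_0\G]=[\pi^\ast\F]-2[\F|_H],\qquad[\Psi_\infty\G]=z.
\]
Since $[\pi_\ast\pi^\ast\F]=[\F]+[\F|_A]$, this proves \eqref{eq:sheafside}.

Let $h$ be the hyperplane class and $s\in{\rm CH}_\ast(X)$ the Segre class of the conical cycle $CC(\F)$. By \cite[Example 4.1.8]{Ful}, we have $cc_X(\F)=\{(1-h)^{n+1}s\}_0$. By \cite[Theorem 7.6]{Sai17}, the cycle $-CC(\F|_H)$ is the image of $CC(\F)|_H$ under the linear map $T^\ast P|_H\to T^\ast H$, which is finite on its support. So $CC(\F|_H)$ has Segre class $-hs$, and likewise $CC(\F|_A)$ has Segre class $h^2s$. The left side of \eqref{eq:cycleside} is thus
\[
\bigl\{\bigl((1-h)^{n+1}+2h(1-h)^n+h^2(1-h)^{n-1}\bigr)s\bigr\}_0=\{(1-h)^{n-1}s\}_0.
\]
By the Milnor formula \cite[Theorem 5.9]{Sai17}, $z$ is the image of the intersection of $\PP(CC(\F))$ with $\widetilde P$. The hyperplane class of $P^\vee$ pulls back to $\zeta-h$, where $\zeta=c_1(\mathcal O(1))$ on $\PP(T^\ast P)$. So $z$ is the image of $(\zeta-h)^{n-1}\cap\PP(CC(\F))$. This is again $\{(1-h)^{n-1}s\}_0$; the zero section contributes to neither expression.
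\end{proof}

To avoid inverting $p$, we replace Kelly's theorem by resolution of singularities for surfaces.

\begin{proposition}\label{prop:inj}
If $X$ is quasi-projective, then $N^\infty\cap Z_0(X)=N^0$.
\end{proposition}

\begin{proof}
Let $d\geq1$ and $b\in\bK^d_X(\PP^1_s)$, and suppose that $\partial b\in\bK_X^{d-1}(k)$. It suffices to show that $\partial b\in N^{d-1}$. Choose a closed subset $Y\subseteq X\times\PP^1$ supporting $b$, with fibres of dimension $\leq d$ over $\PP^1$. Choose an affine open $j:U\to X$ containing the images of the generic points of $Y$, $Y_0$ and $Y_\infty$.

Let $q\in\bQ^d_U(\PP^1)$ be the image of $b$. Then $q_0=q_\infty$. For a general $g$, formula \eqref{eq:H} defines $H(q)\in\bQ^d_U(\PP^1_s\times\PP^1_t)$. By Lemma \ref{lem:flat}, the generic class $j_!(j^\ast b\otimes\LL(tg))$ extends to a section $c\in\bK^d_X(M)$, where $M\to\PP^1\times\PP^1$ is a succession of blow-ups of points. This section is supported on the pull-back of $Y$, and its image in $\bQ^d_U(M)$ is the pull-back of $H(q)$.

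Write $c_{t=0}$, $c_{t=\infty}$, $c_{s=0}$ and $c_{s=\infty}$ for the restrictions of $c$ to the strict transforms of the four sides. The families
\[
c_{t=0}-b,\qquad c_{t=\infty},\qquad c_{s=0}-c_{s=\infty}
\]
have zero image in $\bQ^d_U$. By the choice of $U$, they lie in $\bK^{d-1}_X(\PP^1)$. For the same reason, the restriction of $c$ to an exceptional curve above a corner differs from a constant family by an element of $\bK^{d-1}_X(\PP^1)$.

The fibre of $M$ above a corner is a point or a connected union of smooth rational curves. So the values of $c$ at any two of its closed points agree modulo $N^{d-1}$. Going around the square, we obtain
\[
\partial b\equiv\partial c_{t=0}\equiv\partial c_{t=\infty}+\partial(c_{s=0}-c_{s=\infty})\equiv0\pmod{N^{d-1}}.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:class}
For every separated $k$-scheme $X$ of finite type, the map
\[
{\rm CH}_0(X)\longrightarrow K_0(X,\Lambda)/N,\qquad[x]\longmapsto[\Lambda_x],
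\]
is an isomorphism. If $X$ is quasi-projective, its inverse is $cc_X$.
\end{theorem}

\begin{proof}
The map is well defined by \ref{s:N}, and the quasi-projective case follows from Propositions \ref{prop:pencil} and \ref{prop:inj}. In general, Chow's lemma gives a proper morphism $\pi:X'\to X$ with $X'$ quasi-projective, which has sections $s_i:X_i\to X'$ over the strata of a stratification of $X$. Put $\sigma(a)=\sum_is_{i!}(a|_{X_i})$. Then $\pi_\ast\sigma={\rm id}$ on Grothendieck groups, over any extension of $k$. Surjectivity follows.

The scheme $X''=X'\times_XX'$ is quasi-projective. The base changes of the $s_i$ give a similar map $\sigma':K_0(X',\Lambda)\to K_0(X'',\Lambda)$, with ${\rm pr}_{1\ast}\sigma'={\rm id}$ and ${\rm pr}_{2\ast}\sigma'=\sigma\pi_\ast$. Hence the kernel of $\pi_\ast$ is the image of $\theta={\rm pr}_{1\ast}-{\rm pr}_{2\ast}$.

Let $z\in Z_0(X)\cap N$. Applying $\sigma$ over $k(t)$, we find an element $n'$ of the subgroup $N$ for $X'$ with $\pi_\ast n'=z$. Then $\sigma z-n'=\theta a''$ for some $a''\in K_0(X'',\Lambda)$. By Proposition \ref{prop:pencil}, $a''$ is congruent modulo $N$ to a zero-cycle $z''$. So the zero-cycle $\sigma z-\theta z''$ on $X'$ lies in $N$, and it is rationally equivalent to zero by Proposition \ref{prop:inj}. Its push-forward to $X$ is $z$, which proves injectivity.
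\end{proof}

\begin{remark}
The existence of $\psi$ is necessary in Theorem \ref{thm:class}. Let $\Lambda$ be a field with $e=[\Lambda(\zeta_p):\Lambda]>1$, and let $X$ be a smooth connected curve. At the generic point of $X$, nearby cycles are the invariants under a pro-$p$ group. Its non-trivial irreducible representations over $\Lambda$ have dimension divisible by $e$. So the generic rank modulo $e$ vanishes on $N+Z_0(X)$, but not on the constant sheaf.
\end{remark}

\end{document}
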